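\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{hyp}[prop]{Hypothesis}
\newtheorem*{prob}{Problem}
\numberwithin{equation}{section}

\newcommand*{\case}[1]{\smallskip\paragraph{\indent\textit{#1}}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lin}{lin}

\begin{document}

\title[Groups of exponent $p$ and $p^2$]{The Modular Isomorphism Problem\\ for groups of exponent $p$ and $p^2$}
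\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime.
We show that a finite group of exponent $p$ is determined by its group algebra over any field of characteristic $p$, and that a finite group of exponent $p^2$ is determined by its group algebra over $\FF_p$.
There is no restriction on the nilpotency class.
We also show that $\FF_pG$ determines $G/\Phi(G)^p$ for every finite $p$-group $G$.
\end{abstract}

\maketitle

\section{Introduction}

A finite $p$-group can be recovered from its group ring over the $p$-adic integers, by the work of Roggenkamp--Scott~\cite{RS87} and Weiss~\cite{Weiss88}.
The Modular Isomorphism Problem is the corresponding question over a field of characteristic $p$, classically over $\FF_p$; its history is told in~\cite{Margolis22}.
For $p=2$ the answer is negative, as shown by Garc\'ia-Lucas--Margolis--del~R\'io~\cite{GMR22}, and Margolis--Sakurai~\cite{MSlift} proved that the known counterexamples are separated by their group rings over $\ZZ/4\ZZ$.
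For odd $p$ the problem is open.

The large classes of groups with a known positive answer mostly have small nilpotency class.
Passi--Sehgal~\cite{PS72} treated the groups of class two and exponent $p$, and Sandling~\cite{Sandling89} showed that $\FF_pG$ determines $G/(G')^p\gamma_3(G)$.
For odd $p$, Hertweck~\cite{Hertweck07} did the same for the quotient by the fourth dimension subgroup.
The closest result to ours is due to Tuzzolo~\cite{Tuzzolo26}, who recently proved for odd $p$ that $\FF_pG$ determines $G/G^p\gamma_p(G)$.
He solved the problem over $\FF_p$ for groups of exponent $p$ and class less than $p$, and for groups of exponent $p^2$ and class at most $p-2$ with $(G')^p=1$.
These bounds come from the Lazard correspondence.
We remove all conditions on the class and on the derived subgroup.

\begin{main}\label{main:A}
Let $p$ be an odd prime, $F$ a field of characteristic $p$, and $G$ and $H$ finite $p$-groups with $FG\cong FH$.
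Suppose that $G$ has an elementary abelian normal subgroup $E$ such that
\begin{enumerate}
\item $C_G(E)$ is abelian, or
\item $C_G(E)$ has exponent at most $p^2$ and $F=\FF_p$.
\end{enumerate}
Then $G\cong H$.
In particular, $G\cong H$ if $G$ has exponent $p$, or if $G$ has exponent $p^2$ and $F=\FF_p$.
\end{main}

The first condition also holds for many groups of large exponent.
Examples are the Sylow $p$-subgroups of the symmetric groups, the unitriangular groups over finite fields of characteristic $p$, and the wreath products $B\wr P$ with $B$ a non-trivial abelian $p$-group and $P$ any finite $p$-group.
Our second result has no hypothesis on the group.

\begin{main}\label{main:B}
Let $p$ be an odd prime and $G$ and $H$ finite $p$-groups with $\FF_pG\cong\FF_pH$.
Then $G/\Phi(G)^p\cong H/\Phi(H)^p$.
In particular, $G/G^p\cong H/H^p$.
\end{main}

We do not solve the problem for all groups of odd order.
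However, both theorems follow from the next one, which confines the difference between $G$ and $H$ to a normal subgroup of a very restricted kind.

\begin{main}\label{main:C}
Let $p$ be an odd prime, $F$ a field of characteristic $p$, and $G$ and $H$ finite $p$-groups with $FG\cong FH$.
Let $E$ be an elementary abelian normal subgroup of $G$.
Then there are $K\trianglelefteq G$ and $L\trianglelefteq H$ of the same order such that
\begin{enumerate}
\item $K\le C_G(E)$, $\Omega_1(K)\le Z(K)$ and $K/Z(K)$ is powerful;
\item $G/K'\cong H/L'$;
\item $G/\Phi(K)^p\cong H/\Phi(L)^p$ if $F=\FF_p$.
\end{enumerate}
\end{main}

The subgroup $K$ is constructed in Section~\ref{sec:prelim}.
The main step is in Section~\ref{sec:approx}.
A homomorphism $G\to\FF_p$ defines a grading of the group algebra, and we show that suitable gradings of this kind coming from $G$ and from $H$ are conjugate by an automorphism close to an inner one.
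Repeating this, we approximate $H$ by units that are homogeneous for the grading by $G/K$.
In Section~\ref{sec:retraction} we construct a homomorphism that replaces units by group elements with Witt vector coefficients.
The theorems are proved in Section~\ref{sec:proof}.

Several of our tools are well known.
The decomposition of the first Hochschild cohomology group by conjugacy classes has been applied to the problem through its dimension, for instance in~\cite{MSfields}.
For the relation between gradings and diagonalizable derivations see~\cite{BR21}, and for the use of truncated exponentials to change a grading see~\cite{Mattarei05}.
Working modulo the square of a relative augmentation ideal is in the spirit of the small group algebra of~\cite{PS72,Sandling89}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $p$ is an odd prime, $k$ is an algebraic closure of $\FF_p$ and $\sigma$ is its Frobenius automorphism.
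Let $G$ be a finite $p$-group.
We write $G'$, $\Phi(G)$, $\gamma_i(G)$ and $Z_i(G)$ for the derived subgroup, the Frattini subgroup and the terms of the lower and upper central series, and $[g,h]=g^{-1}h^{-1}gh$.
The subgroups generated by the $p^i$-th powers and by the elements of order dividing $p^i$ are $G^{p^i}$ and $\Omega_i(G)$.
The group $G$ is \emph{powerful} if $G'\le G^p$, and \emph{$p$-central} if $\Omega_1(G)\le Z(G)$.
In an algebra, brackets denote the Lie commutator unless stated otherwise.

The augmentation map of $kG$ is $\varepsilon$ and its kernel is $\Delta(kG)$.
Since $kG$ is local, isomorphisms of group algebras respect $\varepsilon$.
If $A$ is a non-zero quotient of $kG$, then $V(A)$ is its group of units of augmentation one.
For $N\trianglelefteq G$ put $I_G(N)=\Delta(kN)kG$.
We will use the standard isomorphism
\begin{equation}\label{eq:conormal}
I_G(N)/I_G(N)^2\cong k[G/N]\otimes N/\Phi(N),\qquad (n-1)g\mapsto gN\otimes n\Phi(N),
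\end{equation}
which commutes with conjugation by $G$.

In particular, an isomorphism $\varphi\colon kH\to kG$ induces an isomorphism $k\otimes H/\Phi(H)\to k\otimes G/\Phi(G)$, its \emph{linear part}.
Let $\sigma$ act on coefficients and write $\varphi^\sigma=\sigma\varphi\sigma^{-1}$.
We call $\varphi$ \emph{almost rational} if $\varphi^\sigma\varphi^{-1}$ is unipotent.
This depends only on the linear part of $\varphi$, and it holds if $\varphi$ is defined over $\FF_p$.

The first two lemmas collect known facts.
We include the short proofs.

\begin{lem}\label{lem:canonical}
Let $K$ and $L$ be finite $p$-groups and $\varphi\colon kL\to kK$ an isomorphism.
\begin{enumerate}
\item We have $\varphi(I_L(N_L))=I_K(N_K)$ if $N_X$ denotes any one of
\[
X',\qquad \{\,x\in X\mid x^{p^i}\in X'X^{p^e}\,\}\quad(i,e\ge0),\qquad \Phi(X)\Omega_1(Z(X)).
\]
\item If $\gamma_3(K)\le(K')^p$, then $\gamma_3(L)\le(L')^p$.
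\end{enumerate}
\end{lem}
\begin{proof}
The ideal $I_X(X')$ is generated by the Lie commutators of $kX$.
Adding the $p^e$-th powers of the elements of $\Delta(kX)$ gives $I_X(X'X^{p^e})$.
If $B$ is abelian, then $I_B(\Omega_i(B))$ consists of the elements of $kB$ whose $p^i$-th power is zero.
The center of $kX$ is the direct sum of $kZ(X)$ and the span of the non-central class sums, which is an ideal of the center and lies in $I_X(X')$.
Hence $I_X(\Phi(X)\Omega_1(Z(X)))$ is generated by $I_X(\Phi(X))$ and the central elements whose $p$-th power is zero.
This proves (1).

By \eqref{eq:conormal}, the left and right actions of $kX$ on $I_X(X')/I_X(X')^2$ agree if and only if $\gamma_3(X)\le\Phi(X')$.
As $\Phi(X')\le(X')^p\gamma_4(X)$, this is equivalent to $\gamma_3(X)\le(X')^p$, and (2) follows.
\end{proof}

\begin{lem}\label{lem:pcentral}
Let $P$ be a finite $p$-group.
\begin{enumerate}
\item If the elements of order $p$ in $Z_2(P)$ are central, then $P$ is $p$-central.
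\item If $P$ is $p$-central, then so are $P/\Omega_1(P)$ and $P/Z(P)$.
\item If $P$ is $p$-central, then $|P:P^p|\le|\Omega_1(P)|$.
\end{enumerate}
\end{lem}
\begin{proof}
By Alperin's theorem~\cite{Alperin64}, for odd $p$ a maximal elementary abelian normal subgroup contains every element of order $p$ that centralizes it.
In (1), the group $\Omega_1(Z(P))$ is such a subgroup.

For (2), let $M$ be $\Omega_1(P)$ or $Z(P)$, and let $bM\in Z_2(P/M)$ with $b^p\in M$.
Take $x\in P$ and put $a=[b,x]$.
Then $[a,b]$ is central, so $[a,b]^p=[a,b^p]=1$ and
\[
1=[b^p,x]=a^p[a,b]^{\binom p2}=a^p.
\]
Thus $a\in M$.
So $bM$ is central and (1) applies.

For (3), put $\Omega=\Omega_1(P)$ and $M/\Omega=\Omega_1(P/\Omega)$.
By (2) we have $[M,P]\le\Omega$, so $x\mapsto x^p$ is a homomorphism $M\to\Omega\cap P^p$ with kernel $\Omega$.
By induction $|P:P^p\Omega|\le|M:\Omega|\le|\Omega\cap P^p|$.
Now multiply by $|\Omega:\Omega\cap P^p|$.
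\end{proof}

The next definition describes the gradings that we will be able to control.

\begin{dfn}\label{def:admissible}
Let $C\trianglelefteq G$.
A non-zero $G$-invariant homomorphism $\chi\colon C\to\FF_p$ is \emph{admissible} if there is an abelian subgroup $Y\trianglelefteq G$ with
\begin{equation}\label{eq:Y}
Z(C)\le Y\le C,\qquad [Y,C]\le\Omega_1(Z(C))
\end{equation}
and the following property.
For every $g\in C\setminus\Ker\chi$ and every $\lambda\in\Hom(C_C(g),\FF_p)$ there is $a\in Y$ with $[g,a]\ne1$ and $\lambda(a^p)=0$.
\end{dfn}

Here $a^p$ is central in $C$ by \eqref{eq:Y}.
Note also that $Y\le C_C(Y)\le\Ker\chi$.

\begin{prop}\label{prop:chain}
Let $E$ be an elementary abelian normal subgroup of $G$.
There is a chain $G=C_0>C_1>\dots>C_n=K$ of normal subgroups of $G$, with $n\ge0$, such that
\begin{enumerate}
\item each $C_{i+1}$ is the kernel of an admissible homomorphism $C_i\to\FF_p$;
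\item $E\le Z(K)$, $K$ is $p$-central and $K/Z(K)$ is powerful;
\item $\gamma_3(K)\le(K')^p$.
\end{enumerate}
\end{prop}
\begin{proof}
If $M<C$ are normal subgroups of $G$, some non-zero $G$-invariant homomorphism $C\to\FF_p$ vanishes on $M$.
Suppose that an abelian subgroup $Y\trianglelefteq G$ satisfies \eqref{eq:Y}, is not central in $C$, and is generated by $Z(C)$ and elements of order $p$.
Taking $M=C_C(Y)$, we see that $C$ has an admissible homomorphism whose kernel contains $Y$.

If $E\le C$ is not central in $C$, this applies to $Y=(E\cap Z_2(C))Z(C)$, and the kernel contains $C_C(Y)\ge E$.
So we can descend from $G$ until $E$ is central.
We then continue until we reach a subgroup $K$ with no admissible homomorphism.
We still have $E\le Z(K)$.
Put $Z=Z(K)$.

The group $\Omega_1(Z_2(K))$ has exponent at most $p$.
If it were not contained in $Z$, it would contain some $a\notin Z$ with $aZ$ central in $G/Z$, and the first paragraph would apply to $Y=\langle a\rangle Z$.
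Hence $K$ and $K/Z$ are $p$-central by Lemma~\ref{lem:pcentral}.

Let $B/Z=\Omega_1(K/Z)$.
Then $[B,K]\le\Omega_1(Z)$, so $\Phi(K)$ centralizes $B$.
Therefore $Y=B\cap\Phi(K)Z$ is centralized by $B\Phi(K)$.
In particular $Y$ is abelian, and it satisfies \eqref{eq:Y}.
If $g\in K$ and $|[g,Y]|\ge p^2$, then $C_Y(g)$ has index at least $p^2$ in $Y$, so it cannot contain the kernel of a homomorphism $a\mapsto\lambda(a^p)$ from $Y$ to $\FF_p$.
As $K$ has no admissible homomorphism, it must be generated by the elements $g$ with $|[g,Y]|\le p$.
Choose such elements $g_1,\dots,g_m$ forming a basis of $K/B\Phi(K)$.
The map $y\mapsto([g_i,y])_i$ embeds $Y/Z$ in $\prod_i[g_i,Y]$, so
\[
|B:Z|=|B:Y|\,|Y:Z|\le|B\Phi(K):\Phi(K)Z|\,|K:B\Phi(K)|=|K:\Phi(K)Z|.
\]
Lemma~\ref{lem:pcentral}(3) for $K/Z$ now gives $K^pZ=\Phi(K)Z$, which proves (2).

Finally, $[x^p,y]\equiv[x,y]^p[[x,y],x]^{\binom p2}\equiv1$ modulo $(K')^p\gamma_4(K)$ for $x,y\in K$.
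Since $K'\le K^pZ$, we get $\gamma_3(K)\le(K')^p\gamma_4(K)$, and (3) follows.
\end{proof}

\section{Approximation by homogeneous units}\label{sec:approx}

We use the following notation until the end of this section.

\begin{hyp}\label{hyp:step}\leavevmode
\begin{itemize}
\item $C\trianglelefteq G$ and $\chi\colon C\to\FF_p$ is admissible, with $Y$ as in Definition~\ref{def:admissible}.
\item $\Omega=\Omega_1(Z(C))$, $A=kC$, $\Delta=\Delta(kC)$ and $J=I_C(\Omega)$.
\item $A_i$ is the span of $\chi^{-1}(i)$ for $i\in\FF_p$.
\item $\partial$ is the derivation of $A$ with $\partial(g)=\chi(g)g$ for $g\in C$.
\end{itemize}
\end{hyp}

We have $\partial^p=\partial$.
Hence the restricted Lie algebra $\Der(A)$ of derivations is the direct sum of the spaces
\[
\Der_i=\{\,\delta\mid[\partial,\delta]=i\delta\,\}=\{\,\delta\mid\delta(A_j)\subseteq A_{i+j}\text{ for all }j\,\}\qquad(i\in\FF_p).
\]
Put $\Der_*=\bigoplus_{i\ne0}\Der_i=[\partial,\Der(A)]$.
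We call a derivation $\delta$ \emph{elementary} if $\delta\in\Der_i$ for some $i\ne0$ and there is $z\in\Omega\cap C'$ with
\begin{equation}\label{eq:elementary}
\delta(A)\subseteq(z-1)A,\qquad\delta(Y)\subseteq(z-1)^2A.
\end{equation}
The next lemma is the essential use of the assumption that $p$ is odd.

\begin{lem}\label{lem:elementary}
Every element of $\Der_*$ is a sum of an inner derivation and elementary derivations.
\end{lem}
\begin{proof}
The formula $c(x)=\delta(x)x^{-1}$ identifies $\Der_i$ with the $1$-cocycles $c\colon C\to A_i$ for the conjugation action, and coboundaries give inner derivations.
The module $A_i$ is a direct sum of permutation modules $k[g^C]$, and Shapiro's lemma gives
\[
H^1(C,k[g^C])\cong k\otimes\Hom(S,\FF_p),\qquad S=C_C(g).
\]
For any left transversal $R$ of $S$ in $C$, the class belonging to $\lambda\in\Hom(S,\FF_p)$ is represented by
\[
c(x)=\sum_{r\in R}\lambda(s_r)\,r'gr'^{-1},\qquad\text{where }xr=r's_r,\ r'\in R,\ s_r\in S.
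\]
For $\chi(g)\ne0$ we choose $R$ so that this cocycle gives an elementary derivation.

Take $a\in Y$ with $[g,a]\ne1$ and $\lambda(a^p)=0$, and write $aga^{-1}=zg$ with $1\ne z\in\Omega\cap C'$.
The group $Y$ normalizes $S$, and $|\langle a\rangle S:S|=p$.
Let $T_1$ be a left transversal of $YS$ in $C$ and $T_0\subseteq Y$ a left transversal of $\langle a\rangle S$ in $YS$.
Put $T=T_1T_0$ and $R=\{\,ta^i\mid t\in T,\ 0\le i<p\,\}$.

Fix $x\in C$ and $t\in T$, and write $xt=t'a^js$ with $t'a^j\in R$ and $s\in S$.
Then $xta^i=t'a^{i+j}s[s,a]^i$.
Since $\lambda(a^p)=0$, the elements $ta^i$ contribute
\[
\Bigl(\lambda(s)\sum_{i=0}^{p-1}z^i+\lambda([s,a])\sum_{i=0}^{p-1}iz^i\Bigr)z^j\,t'gt'^{-1}
\]
to $c(x)$.
The two sums equal $(z-1)^{p-1}$ and $-z(z-1)^{p-2}$, so $c(x)\in(z-1)A$.
If $x\in Y$, then $xt\in tY$, so $s\in Y$ by the choice of $T$.
In this case $[s,a]=1$ and $c(x)\in(z-1)^{p-1}A\subseteq(z-1)^2A$.
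\end{proof}

Let $\delta\in\Der_i$ be elementary.
As $z\in Y$, it maps $(z-1)^mA$ into $(z-1)^{m+1}A$.
Hence $\delta^p=0$, and $\delta^m(A)\delta^n(A)=0$ whenever $m+n\ge p$.
It follows that $\exp(t\delta)=\sum_{m<p}t^m\delta^m/m!$, for $t\in k$, is a one-parameter group of automorphisms of $A$.
From $[\partial,\delta^m]=im\delta^m$ we get
\begin{equation}\label{eq:exp}
\exp(\delta)\,\partial\,\exp(\delta)^{-1}=\partial-i\delta.
\end{equation}

Let $\mathbf N$ be the group generated by these automorphisms and the inner automorphisms.
It is a closed connected subgroup of $\mathrm{GL}(A)$, being generated by such subgroups \cite[I.2.2]{Borel91}.
Its Lie algebra $\nn$ is a restricted subalgebra of $\Der(A)$.
It contains the inner and the elementary derivations, so $\Der_*\subseteq\nn$ by Lemma~\ref{lem:elementary}.
Since $z-1\in\Delta^2$ for $z\in C'$, the group $\mathbf N$ acts trivially on $A/\Delta^2$.
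Thus every element of $\nn$ maps $A$ into $\Delta^2$, and in particular is nilpotent.

\begin{lem}\label{lem:toral}
The group $\mathbf N$ acts transitively by conjugation on
\[
\mathcal T=\{\,\tau\in\partial+\nn\mid\tau^p=\tau\,\}.
\]
\end{lem}
\begin{proof}
An inner automorphism changes $\partial$ by an inner derivation.
Together with \eqref{eq:exp}, this shows that $\mathbf N$ acts on $\partial+\nn$, and hence on $\mathcal T$.

Let $\tau\in\partial+\nn$.
As $[\partial,\nn]\subseteq\Der_*\subseteq\nn$, Jacobson's formula for the $p$-th power of a sum \cite[V.7]{Jacobson62} gives $\tau^p-\tau\in\nn$.
So $\tau^p-\tau$ is nilpotent, and $\tau^q\in\mathcal T$ for a fixed power $q\ge\dim A$ of $p$.
The map $\tau\mapsto\tau^q$ is the identity on $\mathcal T$.
Thus $\mathcal T$ is the image of an affine space, and so it is an irreducible variety.

A tangent vector $\delta\in\nn$ to $\mathcal T$ at a point $\tau$ satisfies $(\ad\tau)^{p-1}\delta=\delta$.
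It therefore lies in $[\nn,\tau]$, the image of the differential of the orbit map.
So every orbit has dimension $\dim\mathcal T$, and is open and dense in $\mathcal T$.
Hence there is only one orbit.
\end{proof}

\begin{prop}\label{prop:conjugate}
Let $D$ be a finite $p$-group and $\varphi\colon kD\to A$ an isomorphism.
Define $\theta\in\Hom(D,k)$ by $\theta(d)=\varepsilon\partial\varphi(d)$.
Then $\theta(D)=\FF_p$, and there is $\psi\in\mathbf N$ with $\psi\varphi(d)\in A_{\theta(d)}$ for all $d\in D$.
\end{prop}
\begin{proof}
For $\xi\in\Hom(D,k)$, let $\partial_\xi$ be the derivation of $A$ with $\partial_\xi\varphi(d)=\xi(d)\varphi(d)$.
These derivations commute with each other, and the functionals $\varepsilon\partial_\xi$ form the dual space of $\Delta/\Delta^2$.
Put $\delta=\partial_\theta-\partial$, so that $\varepsilon\delta=0$.
For every $\xi$ we have $[\partial_\xi,\delta]=[\partial,\partial_\xi]\in\Der_*\subseteq\nn$.
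Therefore
\[
\varepsilon\partial_\xi\delta=\varepsilon[\partial_\xi,\delta]=0.
\]
Hence $\delta(A)\subseteq\Delta^2$, and $\delta$ is nilpotent.

Let $\mathfrak a\subseteq\nn$ be the restricted subalgebra generated by $\Der_*$.
It is an ideal of $\Der(A)$, because $\Der_0$ normalizes $\Der_*$.
The image of $\partial$ in $\Der(A)/\mathfrak a$ is central.
So for every sufficiently large power $q$ of $p$,
\[
\partial_{\theta^q}=(\partial_\theta)^q\equiv\partial^q+\delta^q=\partial\mod\mathfrak a,
\]
where $\theta^q(d)=\theta(d)^q$.
Composing with $\varepsilon$ gives $\theta^q=\theta$ for all such $q$.
Thus $\theta$ takes values in $\FF_p$ and $\partial_\theta\in\mathcal T$.
Also $\theta\ne0$, since $\varepsilon\partial\ne0$.
By Lemma~\ref{lem:toral} there is $\psi\in\mathbf N$ with $\psi\partial_\theta\psi^{-1}=\partial$, as required.
\end{proof}

This gives an isomorphism between the group algebras of $\Ker\theta$ and $\Ker\chi$.
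But $\psi$ need not extend to $kG$, so we have to keep track of the rest of the group separately.
We do this modulo the ideal $I_G(\Omega)^2=J^2kG$.
The algebra $kG/J^2kG$ is graded by $G/C$, with identity component $A/J^2$.

\begin{dfn}\label{def:approx}
Let $H$ be a finite $p$-group.
For any $C\trianglelefteq G$, with $J=I_C(\Omega_1(Z(C)))$, an \emph{approximation of $H$ at $C$} consists of a subgroup $D\trianglelefteq H$, an isomorphism $\varphi\colon kD\to kC$ and a homomorphism $\rho\colon H\to V(kG/J^2kG)$ such that
\begin{enumerate}
\item each $\rho(h)$ is homogeneous for the grading by $G/C$, and taking degrees induces an isomorphism $H/D\to G/C$;
\item $\rho(d)$ is the image of $\varphi(d)$ for all $d\in D$.
\end{enumerate}
\end{dfn}

An isomorphism $kH\to kG$ gives an approximation at $G$.

\begin{prop}\label{prop:step}
Under Hypothesis~\ref{hyp:step}, an approximation $(D,\varphi,\rho)$ of $H$ at $C$ gives rise to an approximation $(D_1,\varphi_1,\rho_1)$ at $C_1=\Ker\chi$.
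If $\varphi$ is almost rational, then so is $\varphi_1$.
\end{prop}
\begin{proof}
Take $\theta$ and $\psi$ from Proposition~\ref{prop:conjugate}.
The inner automorphisms form a normal subgroup of $\mathbf N$.
So, after conjugating $\varphi$ and $\rho$ by a unit of $A$, we may assume that $\psi$ is a product of exponentials of elementary derivations.
Let $D_1=\Ker\theta$ and let $\varphi_1\colon kD_1\to kC_1$ be the restriction of $\psi\varphi$.
None of these changes affects the linear part.
Hence, if $\varphi$ is almost rational, then $(\psi\varphi)^\sigma(\psi\varphi)^{-1}$ is unipotent, and so is its restriction $\varphi_1^\sigma\varphi_1^{-1}$.

We now work in $\bar A=A/J^2$ and write $\bar J=J/J^2$.
Since $\Omega\le Y\le C_1$, the derivation $\partial$ acts on $\bar A$, preserves $\bar J$ and kills $Y$.
By \eqref{eq:elementary}, an elementary derivation acts on $\bar A$, maps it into $\bar J$, and kills $Y$ and $\bar J$.
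So $\psi$ acts on $\bar A$ as $1+\delta$, where $\delta$ is a sum of elementary derivations, and $\partial_\theta=\psi^{-1}\partial\psi$ acts as $\partial+[\partial,\delta]$.
In particular,
\begin{equation}\label{eq:agree}
\partial_\theta=\partial\quad\text{on }Y+\bar J.
\end{equation}

Let $h\in H$ and write $\rho(h)=ug$ with $u\in V(\bar A)$ and $g\in G$.
We claim that $u$ is homogeneous modulo $\bar J$ for the grading by $C/C_1$.
Conjugation by $u$ and conjugation by $g$ both preserve the functional $\varepsilon\partial$.
Hence $\theta$ is $H$-invariant, and conjugation by $\rho(h)$ commutes with $\partial_\theta$ on $\bar A$.
As $g$ normalizes $Y$, we get $\partial_\theta(uyu^{-1})=0$ for all $y\in Y$.
Moreover $uyu^{-1}\in y+\bar J$, because $[Y,C]\le\Omega$.
Writing $v=u^{-1}\partial(u)$, we obtain from \eqref{eq:agree} that
\[
0=\partial(uyu^{-1})=u(vy-yv)u^{-1}.
\]
Let $\sum_{x\in C/\Omega}v_xx$ be the image of $v$ in $A/J$.
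Under \eqref{eq:conormal}, the element $y^{-1}vy-v$ corresponds to $\sum_xv_x\,x\otimes[x,y]$.
It vanishes for all $y\in Y$, so the image of $v$ is supported on $C_C(Y)/\Omega\le C_1/\Omega$.
Thus $v$ has degree zero in $A/J$.
The homogeneous components $u_i$ of $u$ in $A/J$ therefore satisfy $iu_i=u_iv$.
One of them, say $u_j$, is a unit.
Then $v=j$ in $A/J$, and $u_i=0$ for $i\ne j$.
This proves the claim.

Now grade $kG/J^2kG$ by $G/C_1$.
By the claim we can write uniquely $\rho(h)=\rho_1(h)+n_h$, where $\rho_1(h)$ is a homogeneous unit and $n_h\in JkG/J^2kG$ has no component in the degree of $\rho_1(h)$.
In the product $\rho(h)\rho(h')$ we have $n_hn_{h'}=0$, and the two mixed terms have no component in the degree of $\rho_1(h)\rho_1(h')$.
So $\rho_1$ is a homomorphism.

For $d\in D$ we have $\rho(d)=(1-\delta)\psi\varphi(d)$ with $\delta\in\Der_*$, and hence $\rho_1(d)=\psi\varphi(d)$.
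This has degree $\theta(d)$, so the degree map $H\to G/C_1$ of $\rho_1$ is surjective with kernel $D_1$.
Finally $\Omega\le\Omega_1(Z(C_1))$, so we may reduce $\rho_1$ modulo $I_G(\Omega_1(Z(C_1)))^2$.
\end{proof}

\section{A logarithmic derivative}\label{sec:retraction}

Let $X$ be a finite $p$-group of class at most two.
By the Baer correspondence~\cite{Baer38}, $X$ is also a Lie ring, whose bracket is the group commutator and in which
\begin{equation}\label{eq:baer}
xy=x+y+\tfrac12[x,y].
\end{equation}
Group homomorphisms are the same as Lie ring homomorphisms.
Let $W$ be the ring of Witt vectors of $k$, and denote its Frobenius automorphism again by $\sigma$.
Then $\wt X=W\otimes X$ is a Lie algebra of finite length over $W$, and a group by \eqref{eq:baer}.
The fixed points of $\sigma$ in $\wt X$ form the subgroup $X$.

\begin{hyp}\label{hyp:X}
The finite $p$-group $X$, its subgroups $\Omega\le T$ and the integer $e\ge2$ satisfy one of the following.
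\begin{enumerate}
\item[(a)] $X$ is abelian, $X^{p^e}=1$, $\Omega=\Omega_1(X)$ and $T=\Omega_{e-1}(X)$.
\item[(b)] $e=2$, and $\Omega=T$ is central, elementary abelian and contains $\Phi(X)$.
\end{enumerate}
\end{hyp}

In both cases $T$ is central, $T^{p^{e-1}}=1$ and $\wt X/\wt T=k\otimes X/T$.
For $u=\sum_xu_xx\in V(kX)$ put $\lin(u)=\sum_xu_x\otimes xT\in k\otimes X/T$.

\begin{prop}\label{prop:retraction}
Under Hypothesis~\ref{hyp:X}, there is a group homomorphism $r\colon V(kX)\to\wt X$ such that
\begin{enumerate}
\item $r(x)=x$ for $x\in X$, and $r$ commutes with the automorphisms of $X$ that preserve $\Omega$;
\item $r(u)$ depends only on $u$ modulo $I_X(\Omega)^2$;
\item the image of $r(u)$ in $k\otimes X/T$ is $\sigma^{e-1}(\lin(u))$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $R$ be the commutative ring $W[X/\Omega]$ and let $a\mapsto\bar a$ be the projection $WX\to R$.
Define a $W$-linear map from $WX$ to the Lie $R$-algebra $R\otimes X$ by $\Lambda(x)=\bar x\otimes x$ for $x\in X$.
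By \eqref{eq:baer},
\begin{equation}\label{eq:leibniz}
\Lambda(ab)=\bar b\Lambda(a)+\bar a\Lambda(b)+\tfrac12[\Lambda(a),\Lambda(b)]\qquad(a,b\in WX).
\end{equation}
Hence $\eta(u)=\bar u^{-1}\Lambda(u)$ is a homomorphism from $(WX)^\times$ to $R\otimes X$ with the product \eqref{eq:baer}.
Write $\eta(u)=\sum_{g\in X/\Omega}g\,\eta_g(u)$ with $\eta_g(u)\in\wt X$, and put $r(u)=\eta_1(u)$.

\case{The map $r$ is a homomorphism on $(WX)^\times$}
This is clear in case (a).
In case (b), put $U=X/\Omega$.
The algebra $kU\otimes\bigwedge U$ is a differential graded algebra with $d(g\otimes\xi)=g\otimes(g\wedge\xi)$.
The image of $\eta(u)$ in $kU\otimes U$ is the closed form $\bar u^{-1}d\bar u$.
So for $g\ne1$ the image of $\eta_g(u)$ in $k\otimes U$ is a multiple of $g$, and $[\eta_g(u),\eta_{g^{-1}}(v)]=0$ for all units $u$ and $v$.
Thus the coefficient of $1$ in $[\eta(u),\eta(v)]$ is $[r(u),r(v)]$, as needed.

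\case{The map $r$ factors through $(kX)^\times$}
By \eqref{eq:leibniz} we have $\Lambda(a^m)=m\bar a^{m-1}\Lambda(a)$, and therefore
\[
\eta(1+pa)=\sum_{m\ge1}(-1)^{m-1}\frac{p^m}{m}\Lambda(a^m).
\]
The coefficient of $1$ in any value of $\Lambda$ lies in $W\otimes\Omega$, which is killed by $p$.
As $p^m/m\in pW$, we get $r(1+pa)=0$.
So $r$ is defined on $V(kX)$, and (1) is clear.
Both $\Lambda$ and $a\mapsto\bar a$ vanish on $(z-1)(z'-1)x$ for $z,z'\in\Omega$ and $x\in X$, which gives (2).

\case{Proof of \textup{(3)}}
Let $\mu\in\Hom(X/T,\FF_p)$ and let $\partial_\mu$ be the derivation $g\mapsto\mu(g)g$ of $k[X/\Omega]$.
Put $\omega=\bar u^{-1}\partial_\mu(\bar u)\in k[X/\Omega]$.
The operator $\partial_\mu+\omega$ is conjugate to $\partial_\mu$, so it equals its own $p$-th power.
Jacobson's formula then gives the classical identity for logarithmic derivatives
\[
\omega=\partial_\mu^{\,p-1}(\omega)+\omega^p.
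\]
Let $m_i$ be the sum of the coefficients of $\omega$ on $\Omega_i(X/\Omega)$.
For $0\le i\le e-2$ this subgroup lies in $T/\Omega$, on which $\mu$ vanishes, so $m_i=m_{i+1}^p$.
Extending $\mu$ linearly, we have $m_0=\mu(r(u))$ and $m_{e-1}=\varepsilon(\omega)=\mu(\lin(u))$.
This proves (3).
\end{proof}

In case (b) we will also need to know that certain commutators are sent into $X$.

\begin{lem}\label{lem:rational}
Let $K$ be a finite $p$-group with $\gamma_3(K)\le(K')^p$, and let $X$ be a quotient of $K$ that satisfies Hypothesis~\ref{hyp:X}\textup{(b)}.
Regard $r$ as a map on $V(kK)$.
If the group commutator $c$ of two elements of $V(kK)$ is central in $kK/I_K(K')^3$, then $r(c)\in X'$.
\end{lem}
\begin{proof}
Put $\cc=I_K(K')$.
Since $I_K((K')^p)\subseteq\cc^3$ and $(X')^p=1$, we may assume that $(K')^p=1$.
Then $K'$ is central and elementary abelian, and
\[
\cc/\cc^2\cong k[K/K']\otimes K',\qquad\cc^2/\cc^3\cong k[K/K']\otimes\operatorname{Sym}^2(K').
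\]
Let $c-1$ correspond to $\sum_{n\in K/K'}n\,c_n$ with $c_n\in k\otimes K'$.
For $g\in K$, the element $g^{-1}cg-c$ corresponds to $\sum_nn\,(c_n\cdot[n,g])$ in $\cc^2/\cc^3$, and this is zero by assumption.
A symmetric algebra has no zero divisors, so $c_n=0$ unless $n\in Z(K)/K'$.

We use the notation of the previous proof.
Let $c$ be the commutator of $u$ and $v$, and lift them to units $\hat u,\hat v\in WK$.
The commutator of the lifts has the form $1+\sum_j(z_j-1)a_j$ with $z_j\in K'$ and $a_j\in WK$.
Passing to $WX$ and applying $\eta$ gives
\[
\zeta=[\eta(\hat u),\eta(\hat v)]=\sum_j\bar a_j\otimes z_j\in kU\otimes X'.
\]
This is the image of $\sum_nn\,c_n$, so $\zeta$ is supported on $Z(X)/\Omega$.

On the other hand, $\zeta$ is obtained by applying the bracket $\bigwedge^2U\to X'$ to the closed form $\bar u^{-1}d\bar u\wedge\bar v^{-1}d\bar v$.
The coefficient of $g\ne1$ in a closed $2$-form has the shape $g\wedge\xi$, and the bracket kills it when $g\in Z(X)/\Omega$.
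Hence $\zeta$ is supported on $\{1\}$.
So $r(c)$, the coefficient of $1$ in $\zeta$, is also the sum of all coefficients of $\zeta$, which is $[\lin(u),\lin(v)]$.
By Proposition~\ref{prop:retraction}(3),
\[
r(c)=[r(u),r(v)]=\sigma([\lin(u),\lin(v)])=\sigma(r(c)).
\]
As $r(c)\in W\otimes X'$, this means $r(c)\in X'$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

Assume that $FG\cong FH$ and let $E$ be as in Theorem~\ref{main:C}.
The existence of an isomorphism is expressed by polynomial equations over $\FF_p$, so $kG\cong kH$ by the Nullstellensatz.
If $F=\FF_p$, we take an isomorphism defined over $\FF_p$.
Propositions~\ref{prop:chain} and~\ref{prop:step} now put us in the following situation.

\begin{hyp}\label{hyp:final}\leavevmode
\begin{itemize}
\item $K\trianglelefteq G$ satisfies Theorem~\ref{main:C}(1) and $\gamma_3(K)\le(K')^p$.
\item $(L,\varphi,\rho)$ is an approximation of $H$ at $K$, by which we identify $H/L$ with $Q=G/K$.
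\item If $F=\FF_p$, then $\varphi$ is almost rational.
\end{itemize}
\end{hyp}

By Lemma~\ref{lem:canonical} we also have $\gamma_3(L)\le(L')^p$.
For $P\in\{K,L\}$ we define subgroups $N_P\le\Omega_P\le T_P$ of $P$ in one of two ways.
\begin{enumerate}
\item[(a)] For some $e\ge2$, let $N_P=P'P^{p^e}$, and let $\Omega_P$ and $T_P$ be the preimages of $\Omega_1(P/N_P)$ and $\Omega_{e-1}(P/N_P)$.
\item[(b)] Let $e=2$, $N_P=\Phi(P)^p$ and $\Omega_P=T_P=\Phi(P)\Omega_1(Z(P))$.
\end{enumerate}
As $\Phi(P)$ is central modulo $(P')^p$, the group $P/N_P$ satisfies the corresponding case of Hypothesis~\ref{hyp:X}.
Write $\bar G=G/N_K$ and $\bar K=K/N_K$, and similarly $\bar H$ and $\bar L$.

The conjugation action of $\bar G$ extends $W$-linearly to $\wt K=W\otimes\bar K$.
Define
\[
\wt G=(\wt K\rtimes\bar G)/\{\,(x^{-1},x)\mid x\in\bar K\,\}.
\]
This is an extension with kernel $\wt K$ and quotient $Q$.
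The automorphism $\sigma$ acts on it, and its fixed points form $\bar G$.
Define $\wt L$ and $\wt H$ in the same way.
By a \emph{morphism} between such extensions we mean a group homomorphism that induces the identity on $Q$ and is $W$-linear on the kernels.
Every homomorphism $\bar H\to\wt G$ that induces the identity on $Q$ extends uniquely to a morphism $\wt H\to\wt G$.

\begin{lem}\label{lem:morphisms}
There are morphisms $f\colon\wt H\to\wt G$ and $f^*\colon\wt G\to\wt H$ such that $f(x)=r(\varphi(x))$ for $x\in L$ and $f^*(x)=r(\varphi^{-1}(x))$ for $x\in K$.
\end{lem}
\begin{proof}
Put $\mathfrak b_P=I_P(N_P)+I_P(\Omega_P)^2$.
In case (b) the first summand is contained in the second.
So in both cases $\varphi(\mathfrak b_L)=\mathfrak b_K$ by Lemma~\ref{lem:canonical}.
Since $\Omega_1(Z(K))\le\Omega_K$, the map $\rho$ induces a homomorphism of $Q$-graded algebras
\[
kH/\mathfrak b_LkH\to kG/\mathfrak b_KkG.
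\]
It is bijective on the identity components and every component contains a unit, so it is an isomorphism.
It identifies the two groups of homogeneous units of augmentation one.
On the right these units have the form $ug$ with $u\in V(kK/\mathfrak b_K)$ and $g\in G$.
By Proposition~\ref{prop:retraction}, the rule $ug\mapsto r(u)g$ is a well-defined homomorphism to $\wt G$.
Restricting it to the image of $\bar H$ gives $f$.
The inverse isomorphism gives $f^*$ in the same way.
\end{proof}

By Lemma~\ref{lem:canonical}, the linear part of $\varphi$ induces an isomorphism
\[
\ell\colon k\otimes L/T_L\to k\otimes K/T_K.
\]
By Proposition~\ref{prop:retraction}(3), the morphisms $f$ and $f^*$ induce $\ell^{\sigma^{e-1}}$ and its inverse on these spaces.
Still, $f$ need not be bijective.
For example, if $X=\langle x\rangle\times\langle z\rangle$ with $x$ of order $p^2$ and $z$ of order $p$, then $r$ kills $1+(z-1)x$.
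We repair this with Fitting's lemma.

\begin{lem}\label{lem:fitting}
There is a bijective morphism $\Theta\colon\wt H\to\wt G$ that agrees with $f$ on $[\wt L,\wt L]$ and induces $\ell^{\sigma^{e-1}}$ on $k\otimes L/T_L$.
\end{lem}
\begin{proof}
For large $n$, let $H_1$ be the image and $L_2$ the kernel of $(f^*f)^n$, and put $L_1=H_1\cap\wt L=(f^*f)^n(\wt L)$.
Fitting's lemma gives $\wt L=L_1\oplus L_2$.
Hence $\wt H=L_2\rtimes H_1$, and $f^*f$ restricts to an automorphism of $H_1$.
Likewise $ff^*$ gives $\wt K=K_1\oplus K_2$ and $\wt G=K_2\rtimes G_1$.
Then $f$ maps $H_1$ isomorphically onto $G_1$, and $L_1$ onto $K_1$.

Since $f^*f$ is bijective on $k\otimes L/T_L$, we have $L_2\subseteq W\otimes T_L/N_L$.
So $L_2$ is central in $\wt L$, and it is a $WQ$-module killed by $p^{e-1}$.
The same holds for $K_2$.
It suffices to show that $L_2\cong K_2$ as $WQ$-modules, for such an isomorphism combines with $f|_{H_1}$ to give $\Theta$.

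Write $M(S)=S/([S,S]+p^{e-1}S)$ for a Lie algebra $S$ over $W$.
As $WQ$-modules,
\[
M(\wt L)=M(L_1)\oplus L_2,\qquad M(\wt K)=M(K_1)\oplus K_2,\qquad M(L_1)\cong M(K_1).
\]
By the Krull--Schmidt theorem it remains to see that $M(\wt L)\cong M(\wt K)$.
If $e=2$, these modules are $k\otimes L/\Phi(L)$ and $k\otimes K/\Phi(K)$, and the linear part of $\varphi$ is $Q$-equivariant by Definition~\ref{def:approx}.
If $e>2$, we are in case (a), and the isomorphism follows by induction from the lemma for $e-1$.
\end{proof}

It remains to descend from $W$ to $\ZZ_p$.
A morphism $\alpha\colon\wt G\to\wt G$ is determined by the elements $\alpha(g)g^{-1}\in\wt K$ for $g\in\bar G$.
A decomposition of the additive group of $\bar K$ into cyclic summands identifies $\wt K$ with a product of truncated Witt rings, and so with an affine space over $k$.
In these coordinates the morphisms form an affine algebraic monoid defined over $\FF_p$.
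The units of such a monoid form an open subset and a linear algebraic group \cite[Chapter~3]{Putcha88}.
Let $\mathbf A$ be the closed subgroup of bijective morphisms that fix $\wt K'=[\wt K,\wt K]$ pointwise.
Its Frobenius map is $\alpha\mapsto\alpha^\sigma=\sigma\alpha\sigma^{-1}$.

\begin{lem}\label{lem:connected}
Let $Z$ be the center of $\wt K$.
If $\alpha\in\mathbf A$ acts unipotently on $\wt K/Z$, then $\alpha$ lies in the identity component $\mathbf A^\circ$.
\end{lem}
\begin{proof}
Since $k$ is algebraic over $\FF_p$, the order of $\alpha$ is finite.
We may treat its $p'$-part and its $p$-part separately.
In both cases we join $\alpha$ to $1$ by a family $\alpha_t$, where $t$ runs over an open subset of the affine space $W/p^eW$.

\case{The order of $\alpha$ is prime to $p$}
Then $\alpha$ is trivial on $\wt K/Z$ and on $Q$, and hence on $\wt G/Z$.
So $\kappa(g)=\alpha(g)g^{-1}$ is a $1$-cocycle $\wt G\to Z$, which is $W$-linear on $\wt K$ and kills $\wt K'$.
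The maps $\alpha_t(g)=(t\kappa(g))g$ are morphisms, and they lie in $\mathbf A$ for $t$ in an open set containing $0$ and $1$.

\case{The order of $\alpha$ is a power of $p$}
We use a Cayley transform.
Consider
\[
\Gamma=(\wt G\times_Q\wt G)/\{\,(c,c)\mid c\in\wt K'\,\}.
\]
By \eqref{eq:baer}, the map $x\mapsto(x,-x)$ embeds the additive group of $\wt K$ in $\Gamma$.
Its image $S$ consists of the classes of the pairs $(x,y)\in\wt K\times\wt K$ with $x+y\in\wt K'$, so $S$ is an abelian normal subgroup of $\Gamma$.
As $1+\alpha$ is invertible on $\wt K/\wt K'$, the image of $\{\,(\alpha(g),g)\mid g\in\wt G\,\}$ is a complement to $S$.
So is the image of the diagonal.
The two complements differ by a $1$-cocycle $\kappa$ of $\wt G/\wt K'$ with values in the additive group of $\wt K$.
This means that
\[
\alpha(\kappa(g)^{-1}g)=\kappa(g)g\qquad(g\in\wt G).
\]
For $x\in\wt K$ put $s(x)=\kappa(x)+\frac12[\kappa(x),x]$.
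Then $\kappa(x)^{\pm1}x=x\pm s(x)$, so $s=(\alpha+1)^{-1}(\alpha-1)$ on $\wt K$.
In particular $s$ is $W$-linear and nilpotent.

For each $t$, the cocycle $t\kappa$ defines another complement to $S$.
Its preimage in $\wt G\times_Q\wt G$ maps onto $Q$ and meets $\wt K\times\wt K$ in $\{\,((1+ts)x,(1-ts)x)\mid x\in\wt K\,\}$.
It is therefore the graph of some $\alpha_t\in\mathbf A$.
We have $\alpha_t=(1+ts)(1-ts)^{-1}$ on $\wt K$ and
\[
\alpha_t(g)=\alpha_t(t\kappa(g))\,(t\kappa(g))\,g\qquad(g\in\bar G).
\]
So $\alpha_t$ depends polynomially on $t$, with $\alpha_0=1$ and $\alpha_1=\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:C}]
Part (1) is contained in Hypothesis~\ref{hyp:final}.
For (2), take case (a) with $e$ so large that $N_K=K'$ and $N_L=L'$.
For (3), take case (b).
We have to show that $\bar G\cong\bar H$.
Let $\Theta$ be as in Lemma~\ref{lem:fitting} and put $\alpha=\Theta^\sigma\Theta^{-1}$.
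We claim that $\alpha\in\mathbf A^\circ$.

In case (a) this is immediate from Lemma~\ref{lem:connected}, as $\wt K$ is abelian.
Consider case (b), where $F=\FF_p$.
Since $\varphi$ is almost rational, $\alpha$ induces the unipotent map $(\ell^\sigma\ell^{-1})^\sigma$ on $k\otimes K/T_K$.
So it is unipotent on $\wt K/Z$.
Let $x,y\in L$.
As $\gamma_3(L)\le(L')^p$ and $p\ge3$, the commutator $[x,y]$ is central modulo $I_L(L')^3$.
Hence $\varphi([x,y])$ is central modulo $I_K(K')^3$, and Lemma~\ref{lem:rational} gives
\[
\Theta([x,y])=f([x,y])=r(\varphi([x,y]))\in\bar K'.
\]
These commutators span $[\wt L,\wt L]$ over $W$, so $\Theta^\sigma$ and $\Theta$ agree there.
Thus $\alpha\in\mathbf A$, and Lemma~\ref{lem:connected} proves the claim.

By Lang's theorem \cite[V.16]{Borel91}, the map $\beta\mapsto(\beta^\sigma)^{-1}\beta$ is surjective on the connected group $\mathbf A^\circ$.
Write $\alpha=(\beta^\sigma)^{-1}\beta$.
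Then $(\beta\Theta)^\sigma=\beta\Theta$, so $\beta\Theta$ restricts to an isomorphism $\bar H\to\bar G$ between the groups of fixed points of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:A}]
Take $K\le C_G(E)$ and $L$ from Theorem~\ref{main:C}.
In the first case $K'=1$.
In the second case $K/\Omega_1(K)$ has exponent at most $p$ and is $p$-central by Lemma~\ref{lem:pcentral}, so it is elementary abelian.
Hence $\Phi(K)\le\Omega_1(K)$ and $\Phi(K)^p=1$.
In both cases $G$ is isomorphic to a quotient of $H$, and $|G|=|H|$ gives $G\cong H$.

If $G$ has exponent $p$, let $E$ be a maximal abelian normal subgroup, so that $C_G(E)=E$.
If $G$ has exponent $p^2$, let $E=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:B}]
Apply Theorem~\ref{main:C}(3) with $E=1$.
We have $\Phi(K)^p\le\Phi(G)^p\le G^p$, and likewise for $H$.
The formation of $\Phi(G)^p$ and of $G^p$ commutes with passing to quotients, so both statements follow.
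\end{proof}

The results of Sections~\ref{sec:prelim} and~\ref{sec:approx} apply to every finite $p$-group of odd order.
The quotients in Theorem~\ref{main:C} appear only because the homomorphism $r$ is constructed under Hypothesis~\ref{hyp:X}.
The Modular Isomorphism Problem for odd primes is therefore reduced to the following question, which we leave open.

\begin{prob}
Let $K\trianglelefteq G$ be $p$-central with $K/Z(K)$ powerful.
Suppose that $H$ has an approximation $(L,\varphi,\rho)$ at $K$ with $\varphi$ almost rational.
Is $H$ isomorphic to $G$?
\end{prob}

\end{document}
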